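\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{fact}{Fact}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Tr}{\mathsf{Tr}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\fr}{\mathsf{Fr}}
\newcommand{\Adv}{\mathsf{Adv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\barPi}{\overline{\bm\Pi}}
\newcommand{\explain}[2]{\overset{\text{\tiny #1}}{#2}}

\title{Universality of Hadamard--Diagonal Products Beyond the Birthday Bound:\\
The Optimal Number of Layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

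\begin{abstract}
A standard substitute for a Haar distributed $N\times N$ matrix is a product of $k$
random diagonal matrices separated by Hadamard or Fourier transforms. We determine, up
to a universal constant, how many layers this product needs in order to be
indistinguishable from a Haar matrix by $t$ quantum queries. For every
$t\le N/\mathrm{polylog}(N)$, the answer is $k=\Theta(\log N/\log(N/t))$. In particular,
$O(1/\epsilon)$ layers withstand $N^{1-\epsilon}$ adaptive queries to the matrix, its
inverse, its conjugate and its transpose. Earlier guarantees for a bounded number of
layers did not go beyond the birthday bound $t\approx\sqrt N$. The result is universal:
it holds for a class of flat transforms, both with random phases on the unitary group and
with random signs on the orthogonal group. The main step shows that an uncertainty
principle for a matrix implies a Mehler-type decay of correlations on traceless tensors,
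up to orders close to the dimension.
\end{abstract}

\tableofcontents

\section{Introduction}
Sampling a Haar distributed $N\times N$ matrix, or applying it to a vector, takes at
least order $N^2$ operations. It is therefore often replaced by a product of the form
\begin{align}\label{eq:model}
\bm U=\bm D_k\bm H_{k-1}\bm D_{k-1}\cdots\bm D_2\bm H_1\bm D_1,
\end{align}
where the \emph{layers} $\bm D_{1:k}$ are independent diagonal matrices of random signs
or phases, and $\bm H_{1:k-1}$ are fixed fast transforms such as the Hadamard--Walsh
matrix. These products appear in dimension reduction \cite{AL} and in locality sensitive
hashing \cite{AILRS}. When $N=2^n$, they are also among the simplest quantum circuits
that turn a random function into a random unitary on $n$ qubits.

The basic question about \eqref{eq:model} is how large $k$ must be before no experiment
that uses $\bm U$ at most $t$ times can tell it from a Haar matrix. The question has been
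studied in three regimes.
\begin{enumerate}
\item Few queries: Nakata, Hirche, Koashi and Winter \cite{NHKW} showed that $O(t)$
layers fool non-adaptive experiments when $N$ is large compared with $t^2(t!)^2$. They
left the case of larger $t$ open.
\item Up to the birthday bound: Ji, Liu and Song \cite{JLS} conjectured that a constant
number of layers fools all experiments with $t=\mathrm{poly}(n)$. Gulati, Khurana and
Tomer \cite{GKT} recently proved this with five layers. For the related
permutation--phase--Clifford (PFC) ensemble, the distinguishing advantage is $O(t^2/N)$
\cite{MPSY,MH}.
\item Beyond the birthday bound: Brakerski and Yuen \cite{BY} showed that about $\sqrt N$
queries break the PFC ensemble. They asked whether this limit extends to more general
constructions, and mentioned sequential repetition as an example. Huang, Ramkumar and
Wright \cite{HRW} then gave an ensemble that withstands $N/8$ queries. It is built from
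$\log N$ fixed Haar matrices, which have no fast implementation.
\end{enumerate}
These results leave the dependence of $k$ on $t$ undetermined. In particular, they do not
say whether any bounded number of layers can withstand $N^{0.51}$ queries. There is a
reason to doubt it. The Hadamard--Walsh matrix maps some $\sqrt N$-sparse vectors to
$\sqrt N$-sparse vectors, and as a result, some moments of \eqref{eq:model} of order
$k\sqrt N$ are far larger than the Haar moments (Remark \ref{rem:comb}).

\textbf{Our Contribution: } We show that the required number of layers is
$\Theta(\log N/\log(N/t))$ for all $t\le N/\mathrm{polylog}(N)$ (Theorems \ref{thm:main}
and \ref{thm:lower}). Hence, for large fixed $k$, the product \eqref{eq:model} withstands
$N^{1-\Theta(1/k)}$ queries. The upper bound also holds for sequential repetition of the
PFC ensemble (Corollary \ref{cor:pfc}). Our starting point is the mechanism that Dudeja
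and Bakhshizadeh \cite{DB} found behind Hadamard--Haar universality in phase retrieval:
a random diagonal matrix between two Hadamard transforms is delocalized, and once all
factors are centered, delocalization makes the terms of order $r$ in a moment expansion
exponentially small in $r$. They use this mechanism for fixed $r$. We make it work for
$r$ almost as large as $N$.

\subsection{Setup}
\subsubsection{Matrix Model}
We treat two cases together.

\paragraph{Real Model} The group $\G$ is $\mathbb O(N)$. The diagonal entries of a layer
are i.i.d.\ uniform signs.

\paragraph{Complex Model} The group $\G$ is $\mathbb U(N)$. The diagonal entries of a
layer are i.i.d.\ and uniform, either on the unit circle or on the $q$-th roots of unity
for an even $q>2t$.

\medskip
In both cases $\bm H_{1:k-1}\in\G$, and $\bm O$ denotes a Haar distributed element of
$\G$. For $\bm H\in\G$, let $\bm Q(\bm H)$ be the matrix with entries $|H_{xy}|^2-1/N$.

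\begin{defn}[Flat Pair]\label{def:flat}
A pair $(\bm H',\bm H)$ of elements of $\G$ is $K$-flat if
\begin{align*}
\max\big\{\|\bm H'\|_\infty,\ \|\bm H\|_\infty,\ \|\bm Q(\bm H')\bm Q(\bm H)\|_\op\big\}
\le\frac{K}{\sqrt N}.
\end{align*}
\end{defn}

If all entries have modulus $N^{-1/2}$, then $\bm Q=\bm0$ and we can take $K=1$. This
covers the Hadamard--Walsh matrix, the discrete Fourier matrix, and the change of basis
between any two mutually unbiased bases. Thus the ensembles of \cite{NHKW} and \cite{JLS}
are included. The condition on $\bm Q$ excludes block diagonal matrices, for which
\eqref{eq:model} never mixes.

\subsubsection{Distinguishers}
A $t$-query algorithm applies $t$ gates chosen from $\bm U,\bm U^*,\overline{\bm U},
\bm U^{\mathsf T}$ and their controlled versions. It may use any workspace and perform any
operations between the queries. Its final amplitudes have degree at most $t$ in the
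entries of $\bm U$ and $\overline{\bm U}$. As in the polynomial method \cite{BBCMW}, its
acceptance probability is therefore a test in the following sense.

\begin{defn}[Tests and Advantage]
A $t$-test is a function $A:\G\to[0,1]$ given by a polynomial of total degree at most $2t$
in the matrix entries and their conjugates. For a random $\bm U\in\G$, set
\begin{align*}
\Adv_t(\bm U)\explain{def}{=}\sup_{t\text{-tests }A}|\E A(\bm U)-\E A(\bm O)|.
\end{align*}
\end{defn}

Left and right translates of a $t$-test are $t$-tests with the same Haar mean. Hence
multiplying $\bm U$ on either side by independent elements of $\G$ cannot increase
$\Adv_t$.

\subsection{Notation}
\paragraph{Linear Algebra} We write $[N]=\{1,\dots,N\}$, and $\bm e_{1:N}$ for the standard
basis of $\C^N$. For a matrix $\bm V$, the adjoint is $\bm V^*$, the entrywise conjugate
is $\overline{\bm V}$, and $\bm V_{S,T}$ is the submatrix with rows in $S$ and columns in
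$T$. The operator, Frobenius and entrywise maximum norms are $\|\cdot\|_\op$,
$\|\cdot\|_\fr$ and $\|\cdot\|_\infty$. The entrywise product is $\odot$, and $\bm I_S$ is
the coordinate projection onto $S\subset[N]$.

\paragraph{Constants} Logarithms are in base $2$, and $N\ge4$. The letter $C$ denotes a
universal constant that may change between occurrences. We make no attempt to optimize
constants.

\section{Main Result}

\begin{thm}\label{thm:main}
There is a universal constant $C_0$ with the following property. Consider the product
\eqref{eq:model} in the real or the complex model, and suppose that:
\begin{enumerate}
\item The number of queries satisfies $1\le t\le N/\log^{C_0}N$.
\item Each pair $(\bm H_{j+1},\bm H_j)$ is $K$-flat, where $K\le(N/t)^{1/10}$.
\end{enumerate}
Then,
\begin{align}\label{eq:main}
\Adv_t(\bm U)\le5N^2\left(\frac tN\right)^{(k-2)/500}.
\end{align}
\end{thm}

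For example, fix $\epsilon>0$ and take $k=2+\lceil1500/\epsilon\rceil$ layers separated by
Hadamard--Walsh matrices. For large $N$, every algorithm making $N^{1-\epsilon}$ queries
has advantage at most $5/N$. The next result shows that no other way of using $k$ diagonal
matrices improves on the order of $k$.

\begin{thm}\label{thm:lower}
Let $\bm U=\Phi(\bm d_1,\dots,\bm d_k)$ take values in $\G$, where $\bm d_{1:k}$ are
random vectors in $\C^N$ and $\Phi$ is a fixed map which is affine in each argument. If
$1\le t\le N$ and
\begin{align*}
\left(\frac{2eN}{t}\right)^{k-1}\le\frac{N}{8e},
\end{align*}
then an algorithm making $t$ non-adaptive forward queries distinguishes $\bm U$ from
$\bm O$ with advantage at least $1-2^{-t}$.
\end{thm}

Theorem \ref{thm:lower} applies to \eqref{eq:model} with arbitrary fixed $\bm H_{1:k-1}$.
It also applies to any fixed circuit, with clean ancillas, that implements $\bm U$ using
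$k$ possibly controlled diagonal gates on $n$ qubits. Together, the two theorems answer
the question in the introduction.

\begin{cor}\label{cor:layers}
Let $t$ and $\bm H_1,\bm H_2,\dots$ satisfy the assumptions of Theorem \ref{thm:main}, and
let $k_\star$ be the least $k$ for which $\Adv_t(\bm U)\le1/4$. Then,
\begin{align*}
1+\frac{\log(N/8e)}{\log(2eN/t)}\;\le\;k_\star\;\le\;3+\frac{500\log(20N^2)}{\log(N/t)}.
\end{align*}
In particular, $k_\star=\Theta(\log N/\log(N/t))$ with universal constants. The same
bounds hold if only non-adaptive forward queries are allowed, as in \cite{NHKW}.
\end{cor}

The proof of Theorem \ref{thm:main} also shows that the $\sqrt N$ limit found in \cite{BY}
does not survive a bounded number of repetitions.

\begin{cor}\label{cor:pfc}
Let $N=2^n$ and $1\le t\le N/\log^{C_0}N$. Let
$\bm U=(\bm P_k\bm D_k\bm C_k)\cdots(\bm P_1\bm D_1\bm C_1)$ with independent factors,
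where $\bm P_j$ is a uniform permutation matrix, $\bm D_j$ is a layer of $N$-th roots of
unity, and $\bm C_j$ is a uniform Clifford unitary. Then \eqref{eq:main} holds.
\end{cor}

\section{Related Work}

\paragraph{Universality for Structured Matrices} Dudeja and Bakhshizadeh \cite{DB} proved
that linearized message passing has the same limit for sub-sampled Hadamard and Haar
matrices. They center each factor of a matrix product, sort index tuples by their
coincidences (following Tulino et al.\ \cite{TCSV}), and combine Mehler's formula with an
entrywise bound on a random diagonal matrix conjugated by the Hadamard matrix. Later work
covers general first order methods and more deterministic matrices \cite{DSL,GJKP}. These
arguments concern moments of fixed order, so the number of coincidence patterns is a
constant. For us that number is the main difficulty.

\paragraph{Designs and Pseudorandom Unitaries} Metger, Poremba, Sinha and Yuen \cite{MPSY}
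introduced the PFC ensemble, and Ma and Huang \cite{MH} proved its adaptive security.
Inverse queries are treated in \cite{MH}, and conjugate and transpose queries by Schuster
et al.\ \cite{SMLBH}. Repeating the ensemble $k$ times reduces the non-adaptive error to
$O(t^2/N)^k$ \cite{MPSY}, which gives nothing for $t\gg\sqrt N$. Brakerski, Ozer and
Silberstein \cite{BOS} show that adding a second Clifford does not take the ensemble past
$\sqrt N$ queries. The two works closest to ours are \cite{GKT} and \cite{HRW}. The first
studies the same ensemble and needs far fewer layers than our constants give when $t$ is
small. The second reaches $t=N/8$, which is a polylogarithmic factor beyond our range, but
uses $\log N$ unstructured matrices. For $t=N^{1-\epsilon}$, Theorem \ref{thm:main}
replaces these by $O(1/\epsilon)$ Hadamard transforms. Theorem \ref{thm:lower} is a
dimension count, similar in spirit to the counting bounds of \cite{BY}.

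\paragraph{Key-Alternating Ciphers} The closest classical statement is the theorem of Chen
and Steinberger \cite{CS} that $k$ rounds of a key-alternating cipher withstand about
$N^{k/(k+1)}$ queries. Corollary \ref{cor:layers} gives a trade-off of the same shape for
unitary matrices, without the exact exponent.

\paragraph{Tools Taken from Elsewhere} The sum over representations in Section
\ref{sec:reduction} follows the method of Diaconis and Shahshahani \cite{DS}, with
representations graded by degree as in \cite{EKLM}. The operator estimate in Lemma
\ref{lem:uncertainty} adapts the analysis of monogamy-of-entanglement games by Tomamichel,
Fehr, Kaniewski and Wehner \cite{TFKW}. The coloring in Lemma \ref{lem:coloring} is one
round of the deterministic coin tossing of Cole and Vishkin \cite{CV}. Proposition
\ref{prop:deloc} rests on an inequality of Rudelson and Vershynin \cite{RV}.

\section{Proof Overview}\label{sec:overview}
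The even and odd layers play different roles. We condition on the even layers and absorb
them into the blocks $\bm W_j=\bm H_{2j}\bm D_{2j}\bm H_{2j-1}$. These blocks turn out to
be delocalized in a stronger sense than the $\bm H_j$. We then average over the odd
layers.

\begin{defn}[Delocalization Parameter]
For $\bm W\in\G$ and $s\ge1$, set
\begin{align*}
\eta_s(\bm W)\explain{def}{=}\max\Big\{\|\bm Q(\bm W)\|_\op,\
\max_{|S|,|T|\le s}\|\bm W_{S,T}\|_\op\Big\}\in[0,1].
\end{align*}
\end{defn}

A small value of the second quantity is an uncertainty principle: $\bm W$ does not map any
$s$-sparse vector close to an $s$-sparse vector.

\begin{defn}[Traceless Tensors]\label{def:traceless}
Let $I$ be a set of $r$ slots, each marked $+$ or $-$. The associated tensor
representation of order $r$ acts on $(\C^N)^{\otimes I}$ by
$\rho(\bm W)=\bigotimes_{i\in I}\bm W^{(i)}$, where $\bm W^{(i)}=\bm W$ on slots marked $+$
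and $\bm W^{(i)}=\overline{\bm W}$ on slots marked $-$.
\begin{enumerate}
\item In the complex model, a pair of slots is admissible if its marks differ. In the
real model, all pairs are admissible.
\item Let $\bm\omega=N^{-1/2}\sum_x\bm e_x\otimes\bm e_x$. For an admissible pair $e$, let
$\bm\Omega_e$ act as $\bm\omega\bm\omega^*$ on $e$ and as the identity on the other slots.
\item A tensor $\bm v$ is traceless if $\bm\Omega_e\bm v=\bm0$ for all admissible $e$.
\end{enumerate}
We write $\bm\Pi\explain{def}{=}\E\rho(\bm D)$, where $\bm D$ is a layer.
\end{defn}

Since $(\bm W\otimes\overline{\bm W})\bm\omega=\bm\omega$ for $\bm W\in\G$, the traceless
tensors form an invariant subspace. The operator $\bm\Pi$ is an average over a subgroup of
$\G$, so it is an orthogonal projection that preserves this subspace. We derive Theorem
\ref{thm:main} from two propositions.

\begin{prop}\label{prop:decay}
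Let $\rho$ have order $r$, where $1\le r\le2t\le N$. For every $\bm W\in\G$ and every
traceless $\bm v$,
\begin{align*}
\|\bm\Pi\rho(\bm W)\bm\Pi\bm v\|\le\left(C\log^3N\cdot\eta_r(\bm W)^{1/27}\right)^r\|\bm v\|.
\end{align*}
\end{prop}

\begin{prop}\label{prop:deloc}
Let $(\bm H',\bm H)$ be $K$-flat, let $\bm D$ be a layer, and let $1\le t\le N/4$. Then,
\begin{align*}
\E\,\eta_{2t}(\bm H'\bm D\bm H)\le CK\log^2N\sqrt{t/N}.
\end{align*}
\end{prop}

Proposition \ref{prop:decay} takes the place that Mehler's formula has in \cite{DB}. That
formula shows that two Gaussians with correlation $\theta$ have correlation $\theta^r$ at
Hermite degree $r$, and traceless tensors are the counterpart of Hermite polynomials on
$\G$. The essential point is that the quantity in parentheses contains no power of $r$.

\paragraph{Outline of the Remaining Paper}
\begin{enumerate}
\item Section \ref{sec:reduction} deduces Theorem \ref{thm:main} from the two propositions.
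\item Section \ref{sec:ideas} develops the tools for Proposition \ref{prop:decay}, and
Section \ref{sec:decay} combines them.
\item Section \ref{sec:deloc} proves Proposition \ref{prop:deloc}.
\item Appendices \ref{app:lower} and \ref{app:pfc} prove Theorem \ref{thm:lower} and the
corollaries. Appendix \ref{app:facts} states the cited results that we use.
\end{enumerate}

\section{Proof of Theorem \ref{thm:main}}\label{sec:reduction}
Put $R=N/t$, so that $R\ge\log^{C_0}N\ge2^{C_0}$. Call $\bm W\in\G$ \emph{good} if
$\eta_{2t}(\bm W)\le R^{-1/4}$. For $C_0$ large we have
$C\log^3N\cdot R^{-1/108}\le R^{-1/125}$. Hence Proposition \ref{prop:decay} gives, for
good $\bm W$ and traceless $\bm v$ of order $1\le r\le2t$,
\begin{align}\label{eq:good}
\|\bm\Pi\rho(\bm W)\bm\Pi\bm v\|\le R^{-r/125}\|\bm v\|.
\end{align}
Consider a product with independent layers $\bm D'_{0:m}$:
\begin{align}\label{eq:blocks}
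\bm V=\bm D'_m\bm W_m\bm D'_{m-1}\cdots\bm D'_1\bm W_1\bm D'_0.
\end{align}
We first treat fixed blocks, for which we get a multiplicative error.

\begin{lem}[Fixed Blocks]\label{lem:fixed}
Suppose that at least $g$ of the fixed matrices $\bm W_{1:m}\in\G$ are good, and that
$\varepsilon=4N^2R^{-g/125}\le1$. Then every polynomial $A$ of degree at most $2t$ in the
entries and their conjugates satisfies
\begin{align*}
|\E A(\bm V)-\E A(\bm O)|\le\varepsilon\cdot\E|A(\bm O)|.
\end{align*}
\end{lem}
\begin{proof}
Let $\lambda$ range over the inequivalent irreducible unitary representations of $\G$ that
occur in tensor representations. Let $d_\lambda$ be the dimension of $\lambda$, and let
$r(\lambda)$ be the least order of a tensor representation containing it. Only the trivial
representation has $r(\lambda)=0$. We make two observations.
\begin{enumerate}
\item A copy of $\lambda$ in a tensor representation of order $r(\lambda)$ consists of
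traceless tensors. Indeed, contracting an admissible pair against $\bm\omega$ is an
equivariant map into a tensor representation of order $r(\lambda)-2$. On the copy of
$\lambda$ it is zero or injective, and minimality rules out the second case.
\item We have $\sum_{\lambda:r(\lambda)=r}d_\lambda^2\le(2N^2)^r$. Indeed, the matrix
coefficients of these representations are linearly independent, and they lie in the span
of the monomials of degree $r$ in $2N^2$ variables.
\end{enumerate}
By independence and $\bm\Pi^2=\bm\Pi$,
\begin{align*}
\E\rho(\bm V)=(\bm\Pi\rho(\bm W_m)\bm\Pi)\cdots(\bm\Pi\rho(\bm W_1)\bm\Pi).
\end{align*}
Each factor is a contraction that preserves traceless tensors. The first observation and
\eqref{eq:good} therefore give $\|\E\lambda(\bm V)\|_\op\le R^{-g\,r(\lambda)/125}$ whenever
$r(\lambda)\le2t$.

Every monomial of degree $r$ is a matrix coefficient of a tensor representation of order
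$r$. So Schur orthogonality gives the finite expansion
\begin{align*}
A(\bm V)=\sum_{\lambda:r(\lambda)\le2t}d_\lambda\Tr\big(\hat{\bm A}_\lambda\lambda(\bm V)\big),
\qquad\hat{\bm A}_\lambda=\E[A(\bm O)\lambda(\bm O)^*].
\end{align*}
The trivial representation contributes $\E A(\bm O)$, and
$\|\hat{\bm A}_\lambda\|_\op\le\E|A(\bm O)|$. Hence,
\begin{align*}
|\E A(\bm V)-\E A(\bm O)|
\le\E|A(\bm O)|\sum_{1\le r(\lambda)\le2t}d_\lambda^2\,\|\E\lambda(\bm V)\|_\op
\le\E|A(\bm O)|\sum_{r\ge1}(\varepsilon/2)^r.
\end{align*}
The last sum is at most $\varepsilon$.
\end{proof}

\begin{lem}[Random Blocks]\label{lem:random}
Suppose that $\bm W_{1:m}$ are independent of each other and of $\bm D'_{0:m}$, and that
each is good with probability at least $1-R^{-1/100}$. Then
$\Adv_t(\bm V)\le5N^2R^{-m/250}$.
\end{lem}
\begin{proof}
We may assume $4N^2R^{-m/250}\le1$, since otherwise the claim is trivial. By a union bound
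over subsets of $[m]$, the probability that at least $m/2$ blocks are not good is at most
$2^mR^{-m/200}$. For $C_0\ge1000$, this is at most $R^{-m/250}$. On the complementary event,
condition on the blocks and apply Lemma \ref{lem:fixed} with $g=m/2$. A $t$-test takes values
in $[0,1]$, so the total error is at most $(4N^2+1)R^{-m/250}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The claim is trivial for $k\le2$. Let $m=\lfloor(k-1)/2\rfloor\ge(k-2)/2$, and set
$\bm W_j=\bm H_{2j}\bm D_{2j}\bm H_{2j-1}$ and $\bm D'_j=\bm D_{2j+1}$ in \eqref{eq:blocks}.
Then $\bm U=\bm V$ for odd $k$, and $\bm U=\bm D_k\bm H_{k-1}\bm V$ for even $k$. In both
cases $\Adv_t(\bm U)\le\Adv_t(\bm V)$. Proposition \ref{prop:deloc}, Markov's inequality and
$K\le R^{1/10}$ give, for $C_0$ large,
\begin{align}\label{eq:markov}
\P(\bm W_j\text{ is not good})\le C\log^2N\cdot R^{\frac1{10}-\frac12+\frac14}
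\le\tfrac12R^{-1/100}.
\end{align}
Lemma \ref{lem:random} now yields \eqref{eq:main}.
\end{proof}

\begin{rem}\label{rem:comb}
The multiplicative bound of Lemma \ref{lem:fixed} fails without conditioning on the blocks.
Take the real model with $n$ even and every $\bm H_j$ equal to the Hadamard--Walsh matrix
$\bm H$. Let $\bm\psi$ be the normalized indicator of a subspace of $\mathbb F_2^n$ of
dimension $n/2$. Both $\bm\psi$ and $\bm H\bm\psi$ have $\sqrt N$ non-zero entries, so
$\bm U\bm\psi=\bm H^{k-1}\bm\psi$ with probability at least $2^{-k\sqrt N}$. The $t$-test
$A(\bm U)=\ip{\bm H^{k-1}\bm\psi}{\bm U\bm\psi}^{2t}$ then has
$\E A(\bm U)\ge2^{-k\sqrt N}$, whereas $\E A(\bm O)\le(t/N)^t$. The ratio is exponentially
large when $2k\sqrt N\le t\le N/2$.
\end{rem}

\section{Key Ideas for the Proof of Proposition \ref{prop:decay}}\label{sec:ideas}
Fix a tensor representation $\rho$ with slot set $I$ and order $r\le2t\le N$. The standard
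basis of $(\C^N)^{\otimes I}$ is indexed by tuples $\bm x\in[N]^I$.

\subsection{Matchings}
Let $\M$ be the set of perfect matchings of $I$ into admissible pairs. We view
$\sigma\in\M$ both as a set of pairs and as an involution of $I$ without fixed points. A
tuple $\bm x$ is \emph{compatible} with $\sigma$ if $x_i=x_{\sigma(i)}$ for all $i$.

The operator $\bm\Pi$ is a coordinate projection. In the real model it keeps the tuples in
which every value occurs an even number of times. In the complex model it keeps those in
which every value occurs equally often in $+$ and $-$ slots; for roots of unity this uses
$q>r$. In both models, these are exactly the tuples compatible with some $\sigma\in\M$.

Order $\M$ arbitrarily, and assign each such tuple to the first matching with which it is
compatible. This splits any $\bm u$ in the range of $\bm\Pi$ as
\begin{align}\label{eq:split}
\bm u=\sum_{\sigma\in\M}\bm u_\sigma,
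\end{align}
where the $\bm u_\sigma$ have disjoint supports. For a pair $e=\{i,j\}$, let $\bm\Pi_e$ be
the coordinate projection onto $\{x_i=x_j\}$. Since
$\bm\Omega_e=\bm\Omega_e\bm\Pi_e=\bm\Pi_e\bm\Omega_e$, the operators
\begin{align*}
\bm\Pi_\sigma\explain{def}{=}\prod_{e\in\sigma}\bm\Pi_e,\qquad
\barPi_\sigma\explain{def}{=}\prod_{e\in\sigma}(\bm\Pi_e-\bm\Omega_e)
\end{align*}
are orthogonal projections. The range of $\bm\Pi_\sigma$ contains $\bm u_\sigma$ and the
range of $\barPi_\sigma$.

There can be $r^{\Theta(r)}$ matchings, so the triangle inequality over $\M$ would cost a
power of $r$ per slot. The next three lemmas let us handle large groups of matchings at
once.

\subsection{Centering}
We will replace $\bm u_\sigma$ by its centered version $\barPi_\sigma\bm u_\sigma$. The
centered pieces are no longer orthogonal, but the loss is only a constant per slot.

\begin{lem}\label{lem:centering}
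For the decomposition \eqref{eq:split} and any $\Lambda\subset\M$,
\begin{align*}
\Big\|\sum_{\sigma\in\Lambda}\barPi_\sigma\bm u_\sigma\Big\|
\le3^r\Big(\sum_{\sigma\in\Lambda}\|\bm u_\sigma\|^2\Big)^{1/2}.
\end{align*}
\end{lem}
\begin{proof}
For a perfect matching $\alpha$ of $F\subset I$ into admissible pairs, let
$\bm\omega_\alpha\in(\C^N)^{\otimes F}$ be the product of one copy of $\bm\omega$ on each
pair, and let $\bm\Omega_\alpha=\prod_{e\in\alpha}\bm\Omega_e$. Expanding
$\barPi_\sigma\bm u_\sigma=\prod_{e\in\sigma}(\bm I-\bm\Omega_e)\bm u_\sigma$ gives
\begin{align*}
\sum_{\sigma\in\Lambda}\barPi_\sigma\bm u_\sigma
=\sum_{F\subset I,\ |F|\text{ even}}(-1)^{|F|/2}\sum_{\alpha\text{ on }F}
\bm\Omega_\alpha\bm u^\alpha,\qquad
\bm u^\alpha\explain{def}{=}\sum_{\sigma\in\Lambda:\ \sigma\supset\alpha}\bm u_\sigma.
\end{align*}
Fix $F$ with $|F|=2f$. Each $\sigma$ contains at most one perfect matching of $F$, so
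$\sum_\alpha\|\bm u^\alpha\|^2\le\sum_{\sigma\in\Lambda}\|\bm u_\sigma\|^2$. Write
$\bm\Omega_\alpha\bm u^\alpha=\bm\omega_\alpha\otimes\bm\xi_\alpha$, where
$\|\bm\xi_\alpha\|\le\|\bm u^\alpha\|$.

The inner products $\ip{\bm\omega_\alpha}{\bm\omega_\beta}$ are non-negative for all perfect
matchings $\beta$ of $F$, admissible or not. If $\bm g$ is a standard Gaussian vector in
$\mathbb R^N$, Wick's formula says that $\E\bm g^{\otimes F}=N^{f/2}\sum_\beta\bm\omega_\beta$,
with the sum over all of these matchings. Hence,
\begin{align*}
\sum_\beta\ip{\bm\omega_\alpha}{\bm\omega_\beta}=\frac{\E\|\bm g\|^{2f}}{N^f}
=\prod_{j=0}^{f-1}\Big(1+\frac{2j}N\Big)\le2^{r/2}.
\end{align*}
A symmetric matrix with non-negative entries has norm at most its largest row sum, so
\begin{align*}
\Big\|\sum_\alpha\bm\omega_\alpha\otimes\bm\xi_\alpha\Big\|^2
\le\sum_{\alpha,\beta}\ip{\bm\omega_\alpha}{\bm\omega_\beta}\|\bm\xi_\alpha\|\|\bm\xi_\beta\|
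\le2^{r/2}\sum_{\sigma\in\Lambda}\|\bm u_\sigma\|^2.
\end{align*}
There are at most $2^r$ sets $F$, and $2^r\cdot2^{r/4}\le3^r$.
\end{proof}

\subsection{Uncertainty Principle}
Suppose that a slot $j$ is tied to a slot in a set $B$ on the left of $\rho(\bm W)$, and to
a slot in a disjoint set $B'$ on the right. Given the values on $B$ and $B'$, only a small
submatrix of $\bm W$ acts on $j$. This does not require knowing \emph{which} slots of $B$
and $B'$ are tied to $j$, so it applies to many matchings simultaneously.

\begin{defn}[Separated Rectangle]\label{def:separated}
A set $\Lambda\times\Lambda'\subset\M\times\M$ is a separated rectangle if there are
pairwise disjoint sets $F,B,B',J\subset I$ and a perfect matching $\alpha$ of $F$ such that:
\begin{enumerate}
\item Every member of $\Lambda\cup\Lambda'$ contains $\alpha$.
\item $\sigma(J)\subset B$ for all $\sigma\in\Lambda$, and $\tau(J)\subset B'$ for all
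$\tau\in\Lambda'$.
\item $|J|\ge(r-|F|)/27$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:uncertainty}
Let $\Lambda\times\Lambda'$ be a non-empty separated rectangle. Let $\bm a$ lie in the sum of
the ranges of $\barPi_\sigma$, $\sigma\in\Lambda$, and let $\bm b$ lie in the sum of the
ranges of $\bm\Pi_\tau$, $\tau\in\Lambda'$. Then, for every $\bm W\in\G$,
\begin{align*}
|\ip{\bm a}{\rho(\bm W)\bm b}|\le\eta_r(\bm W)^{r/27}\|\bm a\|\|\bm b\|.
\end{align*}
\end{lem}
\begin{proof}
Write $\eta=\eta_r(\bm W)$. For $L\subset I$ and any matrix $\bm X$, let
$\rho_L(\bm X)=\bigotimes_{i\in L}\bm X^{(i)}$. For a tuple $\bm x$, let $\bm E_{\bm x}$ be
the projection onto the corresponding basis vector, and let $S(\bm x)\subset[N]$ be its set
of values. On the slots $B,B',J$, in this order, define the projections
\begin{align*}
\bm T=\sum_{\bm x\in[N]^B}\bm E_{\bm x}\otimes\bm I\otimes\bm I_{S(\bm x)}^{\otimes J},
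\qquad
\bm T'=\sum_{\bm y\in[N]^{B'}}\bm I\otimes\bm E_{\bm y}\otimes\bm I_{S(\bm y)}^{\otimes J}.
\end{align*}
By condition 2, in a tuple compatible with some $\sigma\in\Lambda$, every value on $J$ also
occurs on $B$. Thus $\bm T\bm a=\bm a$, and likewise $\bm T'\bm b=\bm b$. By condition 1,
$(\bm\Pi_e-\bm\Omega_e)\bm a=\bm a$ and $\bm\Pi_e\bm b=\bm b$ for every $e\in\alpha$. The
pairs of $\alpha$ are disjoint from $B\cup B'\cup J$, and $\rho(\bm W)$ acts unitarily on
the remaining slots. Therefore,
\begin{align}\label{eq:factor}
|\ip{\bm a}{\rho(\bm W)\bm b}|\le\|\bm a\|\|\bm b\|\cdot
\|\bm T\rho_{B\cup B'\cup J}(\bm W)\bm T'\|_\op\cdot
\prod_{e\in\alpha}\|(\bm\Pi_e-\bm\Omega_e)\rho_e(\bm W)\bm\Pi_e\|_\op.
\end{align}
\begin{description}
\item[The common pairs.] In the basis $\{\bm e_x\otimes\bm e_x\}$, the operator
$\bm\Pi_e\rho_e(\bm W)\bm\Pi_e$ is the doubly stochastic matrix $(|W_{xy}|^2)$, and all
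entries of $\bm\Omega_e$ equal $1/N$. So each factor of the product in \eqref{eq:factor}
equals $\|\bm Q(\bm W)\|_\op\le\eta$.
\item[The slots in $J$.] Since $\bm T$ acts trivially on $B'$ and $\bm T'$ acts trivially
on $B$,
\begin{align*}
\bm T\rho_{B\cup B'\cup J}(\bm W)\bm T'
&=(\bm I\otimes\rho_{B'}(\bm W)\otimes\bm I)\,\bm\Delta\,(\rho_B(\bm W)\otimes\bm I\otimes\bm I),\\
\bm\Delta&\explain{def}{=}\sum_{\bm x,\bm y}\bm E_{\bm x}\otimes\bm E_{\bm y}\otimes
\rho_J\big(\bm I_{S(\bm x)}\bm W\bm I_{S(\bm y)}\big).
\end{align*}
The outer factors are unitary. The operator $\bm\Delta$ is block diagonal, and
$|S(\bm x)|,|S(\bm y)|\le r$. Hence $\|\bm\Delta\|_\op\le\eta^{|J|}$.
\end{description}
The total power of $\eta$ is $|F|/2+|J|\ge r/27$, and $\eta\le1$.
\end{proof}

\subsection{Symmetry Breaking}
It remains to cut $\M\times\M$ into separated rectangles. Rectangles that share no rows or
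columns can be summed by the Cauchy--Schwarz inequality at no cost. Accordingly, we call a
collection of non-empty separated rectangles $\{\Lambda_\kappa\times\Lambda'_\kappa\}_\kappa$
a \emph{diagonal family} if the sets $\Lambda_\kappa$ are pairwise disjoint and the sets
$\Lambda'_\kappa$ are pairwise disjoint. Only the number of families will matter.

\begin{lem}\label{lem:coloring}
Let $r\ge2$. There are at most $(8\lceil\log r\rceil+1)^{3r}$ diagonal families whose
rectangles together form a partition of $\M\times\M$.
\end{lem}
\begin{proof}
Identify the slots with distinct binary strings of length $\ell=\lceil\log r\rceil$, ordered
lexicographically, and write $i[h]$ for the $h$-th bit of $i$.
\begin{description}
\item[Step 1: Colors and Types.] Given $(\sigma,\tau)\in\M\times\M$, we color the slots. If
$\sigma(i)=\tau(i)$, put $c(i)=0$. Otherwise, let $h_i$ be the first position at which the
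strings $\sigma(i)$ and $\tau(i)$ differ, and put
\begin{align*}
c(i)=(h_i,b_i,s_i,s'_i),\qquad b_i=\sigma(i)[h_i],\quad
s_i=\bm1\{i<\sigma(i)\},\quad s'_i=\bm1\{i<\tau(i)\}.
\end{align*}
There are $8\ell+1$ colors. The \emph{type} of $(\sigma,\tau)$ is the triple of functions
$(c,c\circ\sigma,c\circ\tau)$ on $I$. There are at most $(8\ell+1)^{3r}$ types, and we show
that each gives one diagonal family.

\item[Step 2: Each Type Splits into Rectangles.] Fix a type $(c,c',c'')$ that occurs, and let
$F=c^{-1}(0)$. This fixes $h_i,b_i,s_i,s'_i$ for $i\notin F$. Define
\begin{align*}
\mathcal L&=\{\sigma\in\M:\ c\circ\sigma=c',\text{ and }\sigma(i)[h_i]=b_i,\
\bm1\{i<\sigma(i)\}=s_i\ \ \forall\,i\notin F\},\\
\mathcal L'&=\{\tau\in\M:\ c\circ\tau=c'',\text{ and }\tau(i)[h_i]=1-b_i,\
\bm1\{i<\tau(i)\}=s'_i\ \ \forall\,i\notin F\}.
\end{align*}
The \emph{key} of a matching $\sigma$ is the list that records the whole string $\sigma(i)$
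for $i\in F$, and the first $h_i-1$ bits of $\sigma(i)$ for $i\notin F$. A pair
$(\sigma,\tau)$ has the given type if and only if $\sigma\in\mathcal L$,
$\tau\in\mathcal L'$, and their keys are equal. Let $\Lambda_\kappa\subset\mathcal L$ and
$\Lambda'_\kappa\subset\mathcal L'$ consist of the matchings with key $\kappa$. The pairs of
the given type are then exactly $\bigcup_\kappa\Lambda_\kappa\times\Lambda'_\kappa$, and
different keys give disjoint sets on both sides. We discard the empty rectangles.

\item[Step 3: Three Distinct Colors.] Take any $(\sigma,\tau)$ of the given type. If
$\sigma(i)=\tau(i)=j$, then $\sigma(j)=\tau(j)=i$. So $F$ and its complement are both
preserved by $\sigma$ and $\tau$. Let $j\notin F$. We claim that the non-zero colors $c(j)$,
$c'(j)=c(\sigma(j))$ and $c''(j)=c(\tau(j))$ are distinct.

The colors of $j$ and $\sigma(j)$ differ in the third coordinate, since exactly one of these
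two slots is the smaller. Similarly, the colors of $j$ and $\tau(j)$ differ in the fourth
coordinate. Since $\sigma(\sigma(j))=j$, the color of $\sigma(j)$ begins with $(h,j[h])$ for
some $h$. Since $\tau(\tau(j))=j$, the color of $\tau(j)$ begins with $(h',1-j[h'])$ for some
$h'$. These two beginnings cannot be equal, which proves the claim.

\item[Step 4: Separation.] Let $\phi$ assign to each non-zero color an independent uniform
label in $\{1,2,3\}$, and set
\begin{align*}
B&=\{i\notin F:\phi(c(i))=1\},\qquad B'=\{i\notin F:\phi(c(i))=2\},\\
J&=\{j\notin F:\phi(c(j))=3,\ \phi(c'(j))=1,\ \phi(c''(j))=2\}.
\end{align*}
The sets $F,B,B',J$ are disjoint. By Step 3, $\E|J|=(r-|F|)/27$, so we can fix $\phi$ for
which condition 3 of Definition \ref{def:separated} holds. Condition 2 holds because
$c\circ\sigma=c'$ on $\mathcal L$ and $c\circ\tau=c''$ on $\mathcal L'$. Finally, all
matchings in $\Lambda_\kappa\cup\Lambda'_\kappa$ have the same restriction to $F$, since the
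key records it. By Step 3 this restriction is a perfect matching of $F$, which gives
condition 1.\qedhere
\end{description}
\end{proof}

\section{Proof of Proposition \ref{prop:decay}}\label{sec:decay}
\begin{proof}
If $\M$ is empty, then $\bm\Pi=\bm0$ and there is nothing to prove. Otherwise $r\ge2$. Since
$\bm\Pi$ is an orthogonal projection that preserves traceless tensors, it suffices to bound
$|\ip{\bm u}{\rho(\bm W)\bm v}|$ for unit vectors $\bm u,\bm v$ in the range of $\bm\Pi$,
with $\bm v$ traceless. Decompose both as in \eqref{eq:split}, and write
$\eta=\eta_r(\bm W)$.
\begin{description}
\item[Step 1: Centering.] We have
$\barPi_\sigma\bm u_\sigma=\prod_{e\in\sigma}(\bm I-\bm\Omega_e)\bm u_\sigma$, so
$\bm u_\sigma-\barPi_\sigma\bm u_\sigma$ lies in the sum of the ranges of the $\bm\Omega_e$.
It is therefore orthogonal to the traceless tensor $\rho(\bm W)\bm v$. Hence,
\begin{align}\label{eq:double}
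\ip{\bm u}{\rho(\bm W)\bm v}=\sum_{\sigma\in\M}\ip{\barPi_\sigma\bm u_\sigma}{\rho(\bm W)\bm v}
=\sum_{(\sigma,\tau)\in\M\times\M}\ip{\barPi_\sigma\bm u_\sigma}{\rho(\bm W)\bm v_\tau}.
\end{align}
\item[Step 2: One Diagonal Family.] The contribution of a diagonal family
$\{\Lambda_\kappa\times\Lambda'_\kappa\}$ to \eqref{eq:double} satisfies
\begin{align*}
\bigg|\sum_\kappa\Big\langle\sum_{\sigma\in\Lambda_\kappa}\barPi_\sigma\bm u_\sigma,\
\rho(\bm W)\sum_{\tau\in\Lambda'_\kappa}\bm v_\tau\Big\rangle\bigg|
&\explain{(a)}{\le}\eta^{r/27}\sum_\kappa
\Big\|\sum_{\sigma\in\Lambda_\kappa}\barPi_\sigma\bm u_\sigma\Big\|\,
\Big\|\sum_{\tau\in\Lambda'_\kappa}\bm v_\tau\Big\|\\
&\explain{(b)}{\le}3^r\eta^{r/27}\sum_\kappa
\Big(\sum_{\sigma\in\Lambda_\kappa}\|\bm u_\sigma\|^2\Big)^{\frac12}
\Big(\sum_{\tau\in\Lambda'_\kappa}\|\bm v_\tau\|^2\Big)^{\frac12}\\
&\explain{(c)}{\le}3^r\eta^{r/27}.
\end{align*}
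Here (a) is Lemma \ref{lem:uncertainty}. Step (b) uses Lemma \ref{lem:centering} and the
disjoint supports of the $\bm v_\tau$. Step (c) is the Cauchy--Schwarz inequality, together
with the disjointness of the $\Lambda_\kappa$ and of the $\Lambda'_\kappa$.
\item[Step 3: Conclusion.] Summing over the families of Lemma \ref{lem:coloring} gives
\begin{align*}
|\ip{\bm u}{\rho(\bm W)\bm v}|\le\left(3\,(8\lceil\log r\rceil+1)^3\,\eta^{1/27}\right)^r.
\end{align*}
The proposition follows because $r\le N$.\qedhere
\end{description}
\end{proof}

\section{Proof of Proposition \ref{prop:deloc}}\label{sec:deloc}
\begin{proof}
Let $d_{1:N}$ be the diagonal entries of $\bm D$, and let $\bm W=\bm H'\bm D\bm H$, so that
$W_{xy}=\sum_zd_zH'_{xz}H_{zy}$. Each $d_z$ is symmetric. We may therefore multiply the $d_z$
by independent uniform signs $\epsilon_z$ without changing their joint law. We bound the two
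parts of $\eta_{2t}(\bm W)$ separately.
\begin{description}
\item[Analysis of the Submatrices.] Let $\bm p_{1:N}\in\C^{2N}$ be the columns of the matrix
obtained by stacking $\bm H'$ on top of $\bm H^*$. Then $\|\bm p_z\|_\infty\le K/\sqrt N$ and
$\|\sum_z\bm p_z\bm p_z^*\|_\op=2$. Moreover, $\bm W$ is the upper right block of
$\sum_zd_z\bm p_z\bm p_z^*$. With $\|\bm X\|_{(s)}=\max_{|T|\le s}\|\bm X_{T,T}\|_\op$, we get
\begin{align*}
\E\max_{|S|,|T|\le2t}\|\bm W_{S,T}\|_\op
&\le\E\Big\|\sum_z\epsilon_zd_z\bm p_z\bm p_z^*\Big\|_{(4t)}\\
&\explain{(a)}{\le}2\,\E\Big\|\sum_z\epsilon_z\bm p_z\bm p_z^*\Big\|_{(4t)}
\explain{(b)}{\le}CK\log^2N\sqrt{t/N}.
\end{align*}
For (a), split $d_z$ into real and imaginary parts. The expectation over the signs is a convex
function of the coefficients in $[-1,1]^N$, and it takes the same value at all vertices of this
cube. Step (b) is Fact \ref{fact:rv}.

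\item[Analysis of $\bm Q(\bm W)$.] Expand $|W_{xy}|^2$ as a double sum over $z,z'$. Since
$|d_z|=1$, the terms with $z=z'$ give the product of the doubly stochastic matrices
$(|H'_{xz}|^2)$ and $(|H_{zy}|^2)$. Subtracting $1/N$ from each entry of this product leaves
$\bm Q(\bm H')\bm Q(\bm H)$. For the other terms, let $Z$ be a uniformly random subset of $[N]$,
and put $\bm W_Z=\bm H'\bm D\bm I_Z\bm H$. Given $z\ne z'$, we have $z\in Z$ and $z'\notin Z$
with probability $1/4$. Hence,
\begin{align}\label{eq:decouple}
\bm Q(\bm W)=\bm Q(\bm H')\bm Q(\bm H)+4\,\E_Z\big[\bm W_Z\odot\overline{\bm W_{Z^c}}\big].
\end{align}
Condition on $Z$ and on $(d_z)_{z\notin Z}$. The matrix $\bm Y=\overline{\bm W_{Z^c}}$ is then
fixed, and $\|\bm Y\|_\op\le1$. Let $\bm L_z$ and $\bm M_z$ be the diagonal matrices formed from
column $z$ of $\bm H'$ and from row $z$ of $\bm H$. Then,
\begin{align*}
\bm W_Z\odot\bm Y=\sum_{z\in Z}d_z\bm X_z,\qquad\bm X_z=\bm L_z\bm Y\bm M_z.
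\end{align*}
We have $\|\bm L_z\|_\op,\|\bm M_z\|_\op\le K/\sqrt N$ and
$\sum_z\bm L_z\bm L_z^*=\sum_z\bm M_z^*\bm M_z=\bm I$. It follows that
\begin{align*}
\sum_{z\in Z}\bm X_z\bm X_z^*\preceq\frac{K^2}N\bm I,\qquad
\sum_{z\in Z}\bm X_z^*\bm X_z\preceq\frac{K^2}N\bm I.
\end{align*}
Insert the signs $\epsilon_z$ and apply Fact \ref{fact:khintchine} to the matrices $d_z\bm X_z$.
Together with \eqref{eq:decouple} and Definition \ref{def:flat}, this gives
\begin{align*}
\E\|\bm Q(\bm W)\|_\op\le\frac K{\sqrt N}+CK\sqrt{\frac{\log N}N}.
\end{align*}
\end{description}
Adding the two bounds proves the proposition.
\end{proof}

\section{Conclusion and Future Work}
We showed that $\Theta(\log N/\log(N/t))$ random diagonal layers, separated by flat
transforms, are necessary and sufficient to imitate a Haar matrix for
$t\le N/\mathrm{polylog}(N)$ queries. The universality has three sources:
\begin{enumerate}
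\item One random layer between two flat transforms satisfies an uncertainty principle at
sparsity close to $N$.
\item An uncertainty principle forces correlations between traceless tensors of order $r$ to
decay exponentially in $r$, by a factor $(t/N)^{\Omega(1)}$ per slot.
\item The representations of order $r$ cost only $2N^2$ per slot, so the number of layers
needed to overcome them is the same for every $r\le2t$.
\end{enumerate}
Several questions remain open.

\paragraph{The Exact Exponent} By Theorem \ref{thm:lower}, $k\ge2$ layers are broken by
$O(N^{1-1/(k-1)})$ queries. Theorem \ref{thm:main} matches this only up to a large constant
multiplying $1/k$ in the exponent, and it says nothing for small $k$. We do not know the least
$k$ that passes the birthday bound.

\paragraph{Linearly Many Queries} Lemma \ref{lem:coloring} and Fact \ref{fact:rv} both lose
logarithmic factors. Our argument would need to avoid both losses to extend Corollary
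\ref{cor:layers} to $t$ proportional to $N$.

\paragraph{Dependent Layers} The proof uses the independence of the layers throughout. It
would be interesting to treat the product in which a single diagonal matrix is reused.

\appendix

\section{Proof of Theorem \ref{thm:lower} and Corollary \ref{cor:layers}}\label{app:lower}
\begin{proof}[Proof of Theorem \ref{thm:lower}]
With $t$ parallel queries, an algorithm can prepare the unit vector
$\bm\varphi(\bm U)=((\bm U\otimes\bm I)\bm\omega)^{\otimes t}$. When
$\bm U=\Phi(\bm d_1,\dots,\bm d_k)$, this is a vector-valued polynomial of degree at most $t$
in each $\bm d_j$. It therefore lies in the span of the coefficients of that polynomial, which
is a fixed subspace of dimension at most
\begin{align*}
\binom{N+t}{t}^k\le\left(\frac{2eN}t\right)^{kt}.
\end{align*}
Let $\bm\Gamma$ be the projection onto this subspace. The algorithm measures $\bm\Gamma$, and so
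it accepts $\bm U$ with probability one.

Let $\bm\Sigma=\E\,\bm\varphi(\bm O)\bm\varphi(\bm O)^*$, and let $\bm O'$ be an independent copy
of $\bm O$. By Fact \ref{fact:invariants} and the bound $(2t-1)!!\le t^t$,
\begin{align*}
\|\bm\Sigma\|_\fr^2=\E|\ip{\bm\varphi(\bm O')}{\bm\varphi(\bm O)}|^2
=\frac{\E|\Tr\,\bm O|^{2t}}{N^{2t}}\le\left(\frac t{N^2}\right)^t.
\end{align*}
Hence the algorithm accepts $\bm O$ with probability
\begin{align*}
\Tr(\bm\Gamma\bm\Sigma)\le\|\bm\Gamma\|_\fr\|\bm\Sigma\|_\fr
\le\left(\left(\frac{2eN}t\right)^{k-1}\frac{2e}N\right)^{t/2}\le2^{-t}.
\end{align*}
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:layers}]
Since $1-2^{-t}>1/4$, Theorem \ref{thm:lower} forces $(2eN/t)^{k_\star-1}>N/(8e)$. This is the
lower bound, and it uses only non-adaptive forward queries. The right side of \eqref{eq:main} is
at most $1/4$ once $k\ge2+500\log(20N^2)/\log(N/t)$, which gives the upper bound.
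\end{proof}

\section{Proof of Corollary \ref{cor:pfc}}\label{app:pfc}
\begin{proof}
The outer factors $\bm P_k$ and $\bm C_1$ cannot increase the advantage. Removing them leaves the
product \eqref{eq:model} with the independent random matrices $\bm H_j=\bm C_{j+1}\bm P_j$. Let
$R=N/t$ and $K=R^{1/10}$. We first show that each pair $(\bm H_{j+1},\bm H_j)$ is $K$-flat with
probability at least $1-6/K^2$.

Let $\bm C$ be a uniform Clifford unitary. By Fact \ref{fact:clifford},
\begin{align*}
N\|\bm C\|_\infty^2=\sum_{x,y}|C_{xy}|^4=1+\|\bm Q(\bm C)\|_\fr^2,
\end{align*}
and this quantity has mean less than $2$. So each of the two entrywise conditions in Definition
\ref{def:flat} fails with probability at most $2/K^2$. Next,
\begin{align*}
\bm Q(\bm H_{j+1})\bm Q(\bm H_j)=\bm Q(\bm C_{j+2})\bm P_{j+1}\bm Q(\bm C_{j+1})\bm P_j.
\end{align*}
The rows and columns of $\bm Q(\bm C)$ sum to zero. If $\bm X$ is symmetric with $\bm X\bm1=\bm0$
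and $\bm P$ is a uniform permutation matrix, then
$\E\bm P\bm X\bm P^*=\frac{\Tr\bm X}{N-1}(\bm I-\bm1\bm1^*/N)$. Applying this with
$\bm X=\bm Q(\bm C_{j+1})\bm Q(\bm C_{j+1})^*$ gives
\begin{align*}
\E\|\bm Q(\bm H_{j+1})\bm Q(\bm H_j)\|_\fr^2=\frac{(\E\|\bm Q(\bm C)\|_\fr^2)^2}{N-1}\le\frac2N.
\end{align*}
So the third condition also fails with probability at most $2/K^2$.

The blocks $\bm W_j=\bm H_{2j}\bm D_{2j}\bm H_{2j-1}$ are independent. By \eqref{eq:markov}, each
fails to be good with probability at most $6R^{-1/5}+\frac12R^{-1/100}\le R^{-1/100}$. Lemma
\ref{lem:random} now gives \eqref{eq:main}, as in the proof of Theorem \ref{thm:main}.
\end{proof}

\section{Some Miscellaneous Facts}\label{app:facts}
Below, $\epsilon_z$ are independent uniform signs.

\begin{fact}[Rudelson and Vershynin \cite{RV}; see also {\cite[Lemma 12.36]{FR}}]\label{fact:rv}
Let $\bm p_1,\dots,\bm p_N\in\C^{2N}$ satisfy $\|\bm p_z\|_\infty\le\mu$, and let $1\le s\le N$.
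With $\|\bm X\|_{(s)}=\max_{|T|\le s}\|\bm X_{T,T}\|_\op$,
\begin{align*}
\E\Big\|\sum_z\epsilon_z\bm p_z\bm p_z^*\Big\|_{(s)}
\le C\mu\sqrt s\,\log^2N\cdot\Big\|\sum_z\bm p_z\bm p_z^*\Big\|_{(s)}^{1/2}.
\end{align*}
\end{fact}

\begin{fact}[Matrix Rademacher Series, {\cite[Theorem 4.1.1]{Tropp}}]\label{fact:khintchine}
Let $\bm X_z$ be finitely many fixed $N\times N$ complex matrices with
$\|\sum_z\bm X_z\bm X_z^*\|_\op\le v$ and $\|\sum_z\bm X_z^*\bm X_z\|_\op\le v$. Then
$\E\|\sum_z\epsilon_z\bm X_z\|_\op\le\sqrt{2v\ln(2N)}$.
\end{fact}

\begin{fact}[First Fundamental Theorem of Invariant Theory, {\cite[Chapter 5]{GW}}]
\label{fact:invariants}
The $\G$-invariant vectors of a tensor representation are spanned by the vectors
$\bm\omega_\sigma=\bigotimes_{e\in\sigma}\bm\omega$, $\sigma\in\M$. In particular,
$\E|\Tr\,\bm O|^{2t}$, which is the dimension of the invariant subspace for $t$ slots of each
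mark, is at most $(2t-1)!!$.
\end{fact}

\begin{fact}[Clifford Unitaries, \cite{DDM,DCEL}]\label{fact:clifford}
All non-zero entries of a Clifford unitary have the same modulus. The Clifford group is a unitary
$2$-design, so a uniform element $\bm C$ satisfies $\E|C_{xy}|^4=2/(N(N+1))$.
\end{fact}

\end{document}
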